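# The classification of two-dimensional character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the two-dimensional character varieties of curves, tame or wild, for every connected complex reductive group. Each is the torus $(\mathbb C^*)^2$ or belongs to one of eleven explicit families. This proves the algebraic form of a conjecture of Boalch. The proof compares the two algebraic structures that the Riemann–Hilbert correspondence puts on the same complex surface.

## 1. Introduction

Let $G$ be a connected complex reductive group. A curve with marked points and irregular types, possibly ramified, determines an affine Poisson variety $M$, the wild character variety. If all irregular types vanish, it is the usual character variety of the punctured curve.

Fix arbitrary conjugacy classes of formal monodromy. The irreducible points with these classes form a symplectic orbifold. Suppose that a connected component $S$ of this orbifold has complex dimension two. We call the normalization $X$ of its closure $\bar S\subset M$ a **character surface**. If the classes are semisimple and no reducible points occur, then $X=S$.

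Boalch [B12, §3.2; B18] conjectured that, apart from the abelian example, the two-dimensional moduli spaces of nonabelian Hodge theory fall into eleven deformation classes. Boalch and Paluba [BP] tested this on a family of $G_2$ character varieties, which they showed to be Fricke cubic surfaces. The main related results are as follows.

- For tame $\mathrm{GL}_n$-connections on $\mathbb P^1$, Kostov [Ko] reduced the two-dimensional case to four basic types. Etingof, Oblomkov and Rains [EOR] related these to del Pezzo surfaces.
- Hiroe and Oshima [HO] classified the corresponding basic spectral types for unramified irregular $\mathrm{GL}_n$-connections on $\mathbb P^1$. Douçot [Do] attached diagrams to ramified ones. Van der Put and Saito [PS] computed the rank two surfaces.
- Su [Su] constructed log Calabi–Yau compactifications of generic tame character varieties for all $G$. This does not give a finite list, since affine log Calabi–Yau surfaces have infinitely many deformation types.
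- In the converse direction, Cao [Ca] realized gravitational instantons of ten of the eleven types as Hitchin spaces.

To my knowledge, even finiteness of the number of types was unknown for general $G$.

**Theorem 1.** *Every character surface $X$ has at most du Val singularities. Let $U$ be its minimal resolution. Either $X\cong(\mathbb C^*)^2$, or the following hold for exactly one type in the table.*

1. *(Betti) $X$ is isomorphic, as an algebraic variety, to a surface in the middle column.*
2. *(de Rham) The moduli space of connections gives $U$ a second algebraic structure. In this structure $U=Y'\setminus F$, where $Y'$ is a smooth projective rational surface and $F$ is an anticanonical divisor of the listed Kodaira type.*
3. *(Dolbeault) Let $V$ be a smooth algebraic symplectic surface with a proper map onto an affine curve. If there is an orientation-preserving homeomorphism $V\cong U$, then $V$ is the complement of a fibre of type $F$ in a rational elliptic surface.*

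| Type | $X$ | $F$ |
|---|---|---|
| $E_8,E_7,E_6$ | a du Val del Pezzo surface of degree $1,2,3$, minus an irreducible nodal anticanonical curve in its smooth locus | $II,III,IV$ |
| $D_4$ | $xyz+x^2+y^2+z^2+ax+by+cz+d=0$ | $I_0^*$ |
| $D_3$ | $xyz+x^2+y^2+ax+by+z+c=0$ | $I_1^*$ |
| $D_2$ | $xyz+x^2+y^2+ax+by+1=0$ | $I_2^*$ |
| $D_1$ | $xyz+x^2+y^2+ax+y=0,\ a\ne0$ | $I_3^*$ |
| $D_0$ | $xyz+x^2+y^2+y=0$ | $I_4^*$ |
| $A_2$ | $xyz+x^2+ax+y+z+b=0$ | $IV^*$ |
| $A_1$ | $xyz+x+y+z+a=0$ | $III^*$ |
| $A_0$ | $xyz+x+y+1=0$ | $II^*$ |

This is exactly Boalch's list. Every type already occurs for $\mathrm{GL}_n$ with $n\le6$ [B12]. The pairs $(Y',F)$ are Sakai's surfaces of additive type [Sa], and the last eight types are Okamoto's spaces of initial conditions for the Painlevé equations. Part 3 applies to the Hitchin system whenever the nonabelian Hodge homeomorphism and properness of the Hitchin map are available, as in the generic setting of [BB].

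**Scope.** There is no restriction on the group, genus, pole orders, ramification or conjugacy classes. As in [BP], the Betti weights are zero and the structure group is constant along the curve. Boalch phrased the conjecture for hyperkähler manifolds. Theorem 1 classifies the underlying algebraic surfaces and makes no assertion about metrics.

**Method.** Call a rational form *logarithmic* if it has at most a logarithmic pole along every prime divisor on every normal model. This property is preserved by dominant pullback. Let $Y$ be a smooth projective surface and $D$ a simple normal crossings (snc) divisor. Then the logarithmic 2-forms regular on $Y\setminus D$ are the sections of $K_Y+D$.

**Theorem 2.** *Let $X$ be an affine du Val surface whose minimal resolution $U$ carries a regular, nowhere vanishing, logarithmic 2-form. Suppose $U$ is biholomorphic to a smooth quasi-projective surface $U'$ with no nonzero regular logarithmic 2-form. Then the conclusions of Theorem 1 hold, with $U'$ as the second algebraic structure.*

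Sections 3–5 verify these hypotheses for character surfaces. Section 6 proves Theorem 2.

## 2. Definitions and quoted results

Fix a Cartan subalgebra $\mathfrak t\subset\mathfrak g$ and a nondegenerate invariant symmetric form $(\,,)$ on $\mathfrak g$. Let $Z$ be the centre of $G$. Let $\Sigma$ be a compact curve of genus $g$ with marked points $a_1,\dots,a_m$.

At $a_i$ take a local coordinate $z$, and put $t=z^{1/r}$ and $\zeta=e^{2\pi\sqrt{-1}/r}$. An irregular type is an element $Q_i\in t^{-1}\mathfrak t[t^{-1}]$ for which
$$H_i'=\{h\in G:\ \mathrm{Ad}_hQ_i(\zeta t)=Q_i(t)\}$$
is nonempty. This set is a coset of the centralizer $H_i$ of $Q_i$. Write
$$\mathfrak g=\mathfrak h_i\oplus\bigoplus_{k\ge1}\mathfrak m_k,$$
where $\mathfrak m_k$ is the sum of the root spaces on which $Q_i$ has a pole of order $k$ in $t$. The type $Q_i$ determines unipotent Stokes groups $\mathrm{Sto}_{i,1},\dots,\mathrm{Sto}_{i,l_i}$ of total dimension $\mathrm{irr}_i=\sum_k k\dim\mathfrak m_k/r$.

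Let $\mathcal R$ be the variety of solutions of
$$\prod_{j=1}^gA_jB_jA_j^{-1}B_j^{-1}\ \prod_{i=1}^mC_i^{-1}h_iu_{i,l_i}\cdots u_{i,1}C_i=1,\tag{1}$$
with $A_j,B_j,C_i\in G$, $h_i\in H_i'$ and $u_{i,k}\in\mathrm{Sto}_{i,k}$. Then $M$ is the affine quotient of $\mathcal R$ by $G\times\prod H_i$. A point is *irreducible* if its differential Galois group lies in no proper parabolic subgroup.

Fix $H_i$-conjugacy classes $\mathcal C_i\subset H_i'$ and elements $h_i^0\in\mathcal C_i$. Put
$$L_i=Z_{H_i}(h_i^0),\qquad \mathbf L=G\times\prod L_i,\qquad \mathcal R^0=\{h_i=h_i^0\text{ for all }i\}\subset\mathcal R.$$
Adding a marked point with $Q=0$ and $\mathcal C=\{1\}$ does not change the character surfaces.

For $G$-valued functions, define 2-forms
$$(f|f')=(f^{-1}df,\ df'\,f'^{-1}),\qquad (f_1|\cdots|f_N)=\sum_{k\ge2}(f_1\cdots f_{k-1}|f_k).$$
Direct expansion gives $(f|f^{-1})=0$ and the cocycle identity
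$$(f|f')+(ff'|f'')=(f|f'f'')+(f'|f'').$$

We use three established facts.

**(F1)** [B14, §9; BY15; BY23] The irreducible points are those with closed orbit and with stabilizer finite modulo $Z$. The irreducible part of $\mathcal R^0$ is smooth, and $\mathbf L/Z$ acts properly on it. The quotient is a symplectic orbifold of dimension
$$(2g-2)\dim G+2\dim Z+\sum_i(\dim G+\mathrm{irr}_i-\dim L_i).\tag{2}$$

**(F2)** [AMM; B14; BY15] The symplectic form $\omega$ pulls back on $\mathcal R^0$ to $-\frac12(f_1|\cdots|f_N)$, where $f_1,\dots,f_N$ are the letters of (1). This is the quasi-Hamiltonian formula, regrouped by the cocycle identity. If the $h_i$ vary in $\mathcal C_i$, one must add, up to sign, the forms
$$\omega_{\mathcal C_i}(\xi\cdot h,\xi'\cdot h)=\tfrac12\big((\xi,\mathrm{Ad}_h\xi')-(\xi',\mathrm{Ad}_h\xi)\big).$$
The Hamiltonian vector field of a function on $M$ lifts to an invariant vector field on the smooth variety $\mathcal R/G$ that preserves every $h_i$.

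**(F3)** (Riemann–Hilbert; [B14, Appendix A; BY15]) Taking Stokes data is an equivalence from connections on algebraic $G$-bundles on $\Sigma\setminus\{a_i\}$, with the given irregular types, to the quotient groupoid of $\mathcal R$. Stokes data vary holomorphically in holomorphic families that have formal normal forms $d-dQ_i-\Lambda_i\,dz/z$ with the $Q_i$ fixed, where $\Lambda_i$ and the formal gauge transformations depend holomorphically on the parameters. This is [Si; BV], applied in a faithful representation.

## 3. The Betti form

**Proposition 3.** *The surface $X$ has du Val singularities, and $\omega$ extends to a regular, nowhere vanishing, logarithmic form on $U$.*

The idea that $\omega$ comes from a class in $K_2$ is due to Fock and Goncharov [FG]; see also [Me]. For generic tame data, compare [Su].

*Proof.* A 2-form on a surface with a pole along a divisor still has a pole along any divisor above it in a finite extension of the function field. The same holds for poles of order at least two. So we may pass to finite extensions.

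**Step 1: $\omega$ is logarithmic.** Let $\mathbb K$ be an algebraic closure of $\mathbb C(S)$. Let $\Omega_{\log}\subset\Omega^2_{\mathbb K/\mathbb C}$ be the $\mathbb C$-span of the forms $d\log a\wedge d\log b$. The cocycle $(f|f')$ defines a central extension of $G(\mathbb K)$ by $\Omega^2_{\mathbb K/\mathbb C}/\Omega_{\log}$. Write $[f]=(f,0)$ in this extension.

Let $B$ be any Borel subgroup defined over $\mathbb C$. On $B(\mathbb K)$ the cocycle factors through the torus $B/[B,B]$, so its values lie in $\Omega_{\log}$. Thus $f\mapsto[f]$ is a homomorphism on $B(\mathbb K)$. It is also a homomorphism on $G(\mathbb C)$.

Suppose first that $G$ is semisimple and simply connected. By Steinberg [St, §§6–7], the kernel of the universal central extension of $G(\mathbb K)$ is generated by the symbols $c_\alpha(a,b)$, and $c_\alpha(a,b^2)$ is a commutator of lifts of torus elements. Every element of $\mathbb K$ is a square, and lifts of torus elements commute in our extension. Hence our extension has a splitting $\varphi$.

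The ratio $\varphi(f)[f]^{-1}$ is a homomorphism to an abelian group on $B(\mathbb K)$, and also on $G(\mathbb C)$. It is therefore trivial on the unipotent radical of $B(\mathbb K)$ and on the perfect group $G(\mathbb C)$.

For general $G$, put $\varphi(fz)=\varphi(f)[z]$ on $G^{sc}(\mathbb K)\times Z^0(\mathbb K)$, where $G^{sc}$ is the simply connected cover of $[G,G]$. This is a homomorphism because $\mathfrak z\perp[\mathfrak g,\mathfrak g]$. It descends to $G(\mathbb K)$ because the kernel of the isogeny consists of constants. In all cases $\varphi(u)=[u]$ for every $\mathbb K$-point $u$ of a Stokes group.

Lift the generic point of $S$ to $\mathcal R^0(\mathbb K)$. We have $[f]=\varphi(f)$ for the letters $h_i^0$ and $u_{i,k}$. Every other letter of (1) occurs together with its inverse, so the central discrepancies cancel. Thus $\prod[f_k]=\varphi(1)=1$. By (F2), $\omega\in\Omega_{\log}$.

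**Step 2: $\omega$ is regular on any resolution of $X$.** Let $h_i^0=s_iv_i$ be the Jordan decomposition. Let $P_i\subset Z_{H_i}(s_i)^0$ be the Jacobson–Morozov parabolic of $\log v_i$, and let $\mathfrak n_i\subset\mathfrak p_i$ be the part of weight at least two. The map
$$H_i\times^{P_i}s_i\exp(\mathfrak n_i)\longrightarrow\overline{\mathcal C_i}$$
is proper and surjective, and $\mathcal C_i\cap s_i\exp(\mathfrak n_i)$ is the $P_i$-orbit of $h_i^0$. The form $\omega_{\mathcal C_i}$ vanishes on this orbit, since $(\mathrm{Ad}_{h_i^0}-1)\mathfrak p_i\subset\mathfrak n_i$ is orthogonal to $\mathfrak p_i$.

Let $R$ be the local ring of a prime divisor on a resolution of $X$. By semistable reduction for reductive quotients, $\operatorname{Spec}R\to M$ lifts to $\mathcal R$ after a finite extension of discrete valuation rings. After a further extension and conjugation, properness lets us assume $h_i\in s_i\exp(\mathfrak n_i)$. Then $\omega=-\frac12(f_1|\cdots|f_N)$ with all letters regular. So $\omega$ has no pole.

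**Step 3: $X\setminus S$ is finite.** The lifted Hamiltonian flows in (F2) preserve the $h_i$ and the stabilizers. So Hamiltonian vector fields preserve $\bar S$ and $\bar S\setminus S$, and they lift to the normalization $X$.

Suppose $X\setminus S$ contains an irreducible curve $E$. Choose $f\in\mathbb C[M]$ nonconstant on $E$. Its Hamiltonian field $v_f$ is tangent to $E$. Since $\omega$ is regular at a general point of $E$, we get $df|_E=\omega(v_f,\cdot)|_E=0$, a contradiction.

Thus $\omega$ trivializes $K_X$ and is regular on resolutions. So $X$ has Gorenstein canonical singularities, which are du Val, and $U\to X$ is crepant. ∎

## 4. The de Rham algebraic structure

### Local models

The Zariski closure of $\langle s_i\rangle$ is the product of a finite cyclic group and a torus $T_i\subset H_i$. Write accordingly $s_i=\sigma_is_i'$, so that $s_i'$ generates a dense subgroup of $T_i$. Choose $\Lambda_i$, with semisimple part in $\operatorname{Lie}T_i$, such that
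$$h_i^0=\sigma_i\exp(2\pi\sqrt{-1}\Lambda_i).$$
By density, *$\Lambda_i$ has no nonzero rational eigenvalue in any representation of $G$.* Also, $L_i$ is the joint centralizer of $Q_i,\Lambda_i,\sigma_i$.

Enlarge $r$ so that all $\sigma_i^r=1$, and add trivial marked points so that $r$ divides $m$. There is then a cyclic cover $\tilde\Sigma\to\Sigma$, totally ramified over the $a_i$ and unramified elsewhere, whose group $\Gamma$ has a generator acting by $t\mapsto\zeta t$ above each $a_i$.

Lift this generator to the trivial bundle on the $t$-disc by left multiplication by $\sigma_i^{-1}$. The connection
$$\nabla_i=d-dQ_i-\Lambda_i\,dz/z$$
is invariant. On the punctured $z$-disc it has irregular type $Q_i$ and formal monodromy $h_i^0$.

**Lemma 4.** *The invariant automorphisms of $\nabla_i$ over $\mathbb C((t))$ are the constants in $L_i$. Every invariant connection with the same polar part as $\nabla_i$ is carried to $\nabla_i$ by a unique invariant element of $G[[t]]$ congruent to $1$ modulo $t$. This also holds in families in which $\Lambda_i$ varies in $\mathfrak h_i^{\sigma_i}$ with fixed eigenvalues.*

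*Proof.* In a faithful representation, a horizontal Laurent series $\sum g_kt^k$ commutes with $Q_i$, by comparison of leading terms. It then satisfies $kg_k=r[\Lambda_i,g_k]$, so it is constant.

For each $l\ge0$, the map
$$\nabla_i:\ t^l\Big(t\mathfrak h_i[[t]]\oplus\bigoplus_k t^{k+1}\mathfrak m_k[[t]]\Big)\longrightarrow t^l\mathfrak g[[t]]\,dt$$
is an equivariant bijection. So an error term in $t^l\mathfrak g[[t]]dt$ can be removed by an invariant $\exp\xi$ with $\xi=O(t^{l+1})$, leaving an error in $t^{2l+1}\mathfrak g[[t]]dt$. Iterate. ∎

### The moduli space

Take $n$ at least the pole order of every $\nabla_i$, and put $J=\prod_iG(\mathbb C[t]/t^n)^\Gamma$, with Lie algebra $\mathfrak j$. The residue pairing identifies $\mathfrak j^*$ with the space of invariant polar parts. Let $O\subset\mathfrak j^*$ be the coadjoint orbit of $(dQ_i+\Lambda_i\,dz/z)_i$.

Consider pairs $(\mathcal P,\nabla)$, where $\mathcal P$ is an equivariant $G$-bundle on $\tilde\Sigma$ with the above local actions, and $\nabla$ is an invariant meromorphic connection, regular away from the ramification points, with polar part in $O$. A *framing* is a point of $\mathcal P$ over a fixed base point together with invariant formal isomorphisms to the models $\nabla_i$. By Lemma 4 the framings form an $\mathbf L$-torsor.

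The stack of equivariant bundles is algebraic, connections with bounded poles are affine over it, and $O$ is locally closed. Framed pairs have no automorphisms. They therefore form an algebraic space $\mathcal D$, locally of finite type.

By Lemma 4, a connection on the punctured curve with the prescribed formal types has a unique extension of this kind. So (F3) gives an $\mathbf L$-equivariant holomorphic bijection
$$\mathrm{RH}:\mathcal D\to\mathcal R^0.$$

**Proposition 5.** *The space $\mathcal D$ is separated and of finite type. Its irreducible locus is Zariski open, and $\mathrm{RH}$ is biholomorphic there.*

*Proof.* **Finite type.** Let $\mathcal V$ be the vector bundle associated with a representation of $G$. By Lemma 4, the residues of a horizontal line subbundle are, up to sign, eigenvalues of the $r\Lambda_i$. Its degree thus lies in a fixed finite set. Taking exterior powers gives the same statement for all horizontal subbundles.

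Let $\tilde a_i$ be the point above $a_i$. A Harder–Narasimhan step of $\mathcal V$ whose slope gap exceeds $\deg K_{\tilde\Sigma}(n\sum\tilde a_i)$ has zero second fundamental form, so it is horizontal. The first horizontal step has bounded slope, and the gaps before it are bounded. Hence $\mu_{\max}(\mathcal V)$ is bounded. Taking a faithful representation shows that the bundles $\mathcal P$ form a bounded family.

The degree bound also bounds horizontal parabolic reductions. So the reducible locus is constructible. It is analytically closed by (F1) and (F3), hence Zariski closed.

**Separatedness.** Suppose two framed families over a smooth curve are isomorphic away from one parameter value. Off the poles, the isomorphism is given by parallel transport from the base point, so it extends to that parameter value. It extends across the finitely many remaining points by Hartogs' theorem.

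**Deformations.** Let $\mathcal E$ and $\mathcal F$ be the sheaves on $\Sigma$ of invariant sections of $\operatorname{ad}\mathcal P$ and $\operatorname{ad}\mathcal P\otimes K_{\tilde\Sigma}$. Then $\mathcal F=\mathcal E^\vee\otimes K_\Sigma$. Put $\mathcal N=\mathcal F+\nabla\mathcal E$, so that $\mathcal N/\mathcal F$ is the tangent space to $O$. The deformation complex of $(\mathcal P,\nabla)$ is
$$\mathcal E\xrightarrow{\ \nabla\ }\mathcal N.$$
Its Serre dual is the subcomplex $\{s\in\mathcal E:\nabla s\in\mathcal F\}\to\mathcal F$, and the inclusion is a quasi-isomorphism. Thus $\mathbb H^2=(\mathbb H^0)^*$, and $\mathbb H^1$ carries a nondegenerate alternating form $\omega'$, which is algebraic in families.

At an irreducible point $\mathbb H^0=\mathfrak z$. So obstructions are detected by the induced $G/[G,G]$-connection, and they vanish because that group is a torus. Hence $\mathcal D$ is smooth there.

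The sheaf $\mathcal F$ has colength $\sum\dim\mathfrak g^{\sigma_i}$ in $\mathcal E\otimes K_\Sigma(\sum a_i)$. Therefore
$$\dim\mathbb H^1=2\dim Z+(2g-2)\dim G+\sum_i(\dim G-\dim\mathfrak g^{\sigma_i})+\dim O.$$
The stabilizer in $\mathfrak g[[t]]$ of the $i$-th polar part is
$$\mathfrak h_i^{\Lambda_i}\oplus t\mathfrak h_i[[t]]\oplus\bigoplus_k t^{k+1}\mathfrak m_k[[t]].$$
The number $\dim(t^j\mathfrak m_k)^\Gamma$ is periodic in $j$ with period $r$ and mean $\dim\mathfrak m_k/r$. It also has period $k$, because the $t^{-k}$ term of $Q_i$ is invariant and acts invertibly on $\mathfrak m_k((t))$. Its sum over $1\le j\le k$ is thus $k\dim\mathfrak m_k/r$. This gives
$$\dim O=\sum_i(\dim\mathfrak g^{\sigma_i}-\dim L_i+\mathrm{irr}_i).$$
So $\dim\mathbb H^1$ equals (2). On the irreducible locus, $\mathrm{RH}$ is therefore a holomorphic bijection between manifolds of the same pure dimension, hence a biholomorphism. ∎

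The action of $\mathbf L/Z$ on the irreducible locus of $\mathcal D$ is proper, since this can be checked analytically. By [KM] the quotient is a separated algebraic space. It gives the smooth locus $S^\circ$ of $S$ a second algebraic structure $S^\circ_{dR}$, on which $\omega'$ is a nowhere vanishing algebraic 2-form. A smooth separated two-dimensional algebraic space of finite type is a quasi-projective surface.

Choose an snc compactification of $S^\circ_{dR}$. The connected components of its boundary correspond to the ends of $S^\circ$. There is one end for each of the finitely many points of $X\setminus S^\circ$, and there is the unique end of the normal affine surface $X$. Let $D'$ be the component corresponding to the last end.

Gluing $U$ to $S^\circ\cup D'$ along $S^\circ$ gives a smooth compact complex surface $Y'$. Rational functions on $S^\circ_{dR}$ extend meromorphically to $Y'$ by Levi's theorem. So $Y'$ is projective by the Chow–Kodaira theorem. We define
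$$U_{dR}=Y'\setminus D'.$$
It is biholomorphic to $U$ and contains $S^\circ_{dR}$ as a Zariski open subset.

## 5. The de Rham surface has no logarithmic 2-forms

**Lemma 6.** *Let $\nabla_s$ be a holomorphic family, over a disc, of invariant connections on a fixed $\mathcal P$ with poles of order at most $n$. Suppose the polar parts lie in $O$ for $s\ne0$. Then the corresponding points of $M$ stay bounded as $s\to0$.*

*Proof.* Work at one pole, with polar parts modulo simple poles. The element $dQ$ is fixed by a maximal torus of $G(\mathbb C[t]/t^n)$. Its orbit under a Borel subgroup is therefore the orbit of a unipotent group, which is closed. Since flag varieties are complete, its full orbit is closed.

The $\Gamma$-fixed locus of this orbit is smooth. Averaging over $\Gamma$ shows that its tangent spaces are those of the $J$-orbits in it. These orbits are thus open and closed in it. So $J\cdot dQ$ is closed.

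After a gauge transformation holomorphic in $s$, we may therefore assume that the polar part is $dQ+\Lambda(s)dz/z$. A further transformation $\exp(\sum t^k\xi_k)$ with $\xi_k\in\mathfrak m_k$ arranges $\Lambda(s)\in\mathfrak h^\sigma$.

The eigenvalues of $\Lambda(s)$ are the constant terms in the Puiseux expansions of the eigenvalues of the coefficient of $dz/z$. These terms are unchanged by conjugation and by adding holomorphic forms. So they do not depend on $s$. Now apply Lemma 4 and (F3). ∎

**Proposition 7.** $H^0(Y',K_{Y'}+D')=0$.

*Proof.* Suppose $\eta$ is a nonzero section. At a point of $S^\circ_{dR}$, consider
$$\iota:H^0(\mathcal F)\to\mathbb H^1,\qquad \kappa:\mathbb H^1\to H^1(\mathcal E).$$
The first map adds a holomorphic Higgs field to $\nabla$. The second records the deformation of $\mathcal P$. They are transposes under Serre duality.

**Case 1: $\iota$ is generically nonzero.** Choose a smooth variety $B$ with a family $(\mathcal P_b,\nabla_b)$ dominating $S^\circ_{dR}$, and sections $\phi_b\in H^0(\mathcal F_b)$ with $\iota(\phi_b)\ne0$. The connections $\nabla_b+s\phi_b$ define a rational map $\psi:B\times\mathbb A^1\dashrightarrow Y'$.

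Their Stokes data are holomorphic on all of $B\times\mathbb A^1$, so no divisor of $B\times\mathbb A^1$ maps into $D'$. Hence $\psi^*\eta$ is regular there. Its $ds$-component is polynomial in $s$ and has at most a logarithmic pole at $s=\infty$, so it vanishes. But at $s=0$ this component is the pullback of $\eta(\iota\phi_b,\cdot)$, which is generically nonzero. This is a contradiction.

**Case 2: $\iota$ is generically zero.** Then $\kappa$ is generically zero too. So the bundle $\mathcal P$ is constant on a nonempty analytic open subset of $S^\circ$. Fix this bundle and equivariant trivializations at the poles, and put $\mathfrak a=H^0(\mathcal E)$.

By Serre duality, the polar parts of invariant connections on $\mathcal P$ form an affine subspace $\mathbb B\subset\mathfrak j^*$ parallel to the annihilator of $\mathfrak a$. Choose an affine-linear section $w\mapsto\nabla_w$ over $\mathbb B$. Connections with the same polar part differ by an element of $H^0(\mathcal F)$, and $\iota=0$. Hence some irreducible component $W$ of $\mathbb B\cap O$ has a dominant map
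$$p:W\dashrightarrow S^\circ_{dR},\qquad w\mapsto(\mathcal P,\nabla_w).$$

Let $w\in W$ be general, and let $\perp$ refer to the Kirillov–Kostant form on $T_wO$. The polar parts of elements of $H^0(\mathcal N)$ form $(\mathfrak aw)^\perp$. Since $\kappa=0$ and $\iota=0$,
$$\mathbb H^1=H^0(\mathcal N)/\nabla\mathfrak a=(\mathfrak aw)^\perp/\mathfrak aw.$$
The Serre pairing of $\phi,\phi'\in H^0(\mathcal N)$ is, up to normalization, $\sum\operatorname{Res}(\xi_i,\phi')$, where $\phi-\nabla\xi_i$ is holomorphic at $\tilde a_i$. This is the Kirillov–Kostant form. Moreover $T_wW=(\mathfrak aw)^\perp$, because $T_wW$ lies in this space, contains $\mathfrak aw$, and surjects onto $\mathbb H^1$.

So $\mathbb H^1$ is a linear symplectic reduction of $T_wO$. After rescaling $\omega'$, we obtain the following formula. If $\xi_1,\xi_2\in\mathfrak j=T_w^*\mathfrak j^*$ restrict on $T_wW$ to $p^*\alpha_1$ and $p^*\alpha_2$, then
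$$\frac{\alpha_1\wedge\alpha_2}{\omega'}=\langle w,[\xi_1,\xi_2]\rangle.\tag{3}$$

The function $f=\eta/\omega'$ is holomorphic on $S^\circ$, so it extends holomorphically to the normal surface $X$. Let $\widehat W$ be the normalization of the closure of $W$ in $\mathbb P(\mathfrak j^*\oplus\mathbb C)$. The map $X\to M$ is finite. So Lemma 6, applied to transversal discs, shows that the nonzero rational function $f\circ p$ has no poles over $\mathfrak j^*$.

Let $E\subset\widehat W$ be a prime divisor at infinity, with local ring $\mathcal O_{\widehat W,E}$. Choose linear coordinates $x_j$ on $\mathfrak j^*$ so that $x_1$ has the largest pole along $E$. The field $\mathbb C(E)$ is finite over the subfield generated by the $x_j/x_1$. So the forms $dx_1/x_1$ and $d(x_j/x_1)$ generate $\Omega^1(\log E)$ over $\mathcal O_{\widehat W,E}$. Equivalently, the forms $dx_j/x_1$ do.

The logarithmic 1-forms that generically vanish on $\ker dp$ form a direct summand of rank two. Choose a basis
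$$\beta_l=\sum_j c_{lj}\,\frac{dx_j}{x_1}\qquad(l=1,2),\quad c_{lj}\in\mathcal O_{\widehat W,E}.$$
Since $\eta$ is logarithmic, $p^*\eta=c\,\beta_1\wedge\beta_2$ with $c\in\mathcal O_{\widehat W,E}$. By (3),
$$f\circ p=c\sum_{j,k}c_{1j}c_{2k}\,\frac{\{x_j,x_k\}}{x_1^2}.$$
The Lie–Poisson brackets $\{x_j,x_k\}$ are linear functions. So $f\circ p$ vanishes along $E$.

Thus $f\circ p$ has zeros but no poles on the normal projective variety $\widehat W$. This is a contradiction. ∎

Propositions 3 and 7 reduce Theorem 1 to Theorem 2.

## 6. Proof of Theorem 2

We use standard surface theory [BHPV]. Choose snc compactifications $(Y,D)$ of $U$ and $(Y',D')$ of $U'$, with $Y$ dominating a projective closure of $X$. Then $D$ supports a divisor of positive square. Both boundaries are connected, since $U$ has one end. Let $\omega$ be the given form on $U$.

### Step 1: the intersection form has nullity one

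Let $\nu$ be the dimension of the radical of the intersection form on $H^2_c(U,\mathbb Q)$. We compute it from each compactification. The exact sequence
$$H^1(Y)\to H^1(D)\to H^2_c(U)\to H^2(Y)\to H^2(D)$$
gives
$$\nu=\dim\operatorname{coker}\big(H^1(Y)\to H^1(D)\big)+\dim\operatorname{rad}\langle D\rangle,$$
where $\langle D\rangle\subset H^2(Y,\mathbb Q)$ is spanned by the components of $D$.

The weight zero part of the cokernel has dimension $b$, the first Betti number of the dual graph of $D$. Let $2a$ be the dimension of its weight one part. Serre duality and the sequence $0\to\mathcal O(-D)\to\mathcal O_Y\to\mathcal O_D\to0$ give
$$h^0(K_Y+D)=p_g(Y)+b+a,\qquad \nu=b+2a+\dim\operatorname{rad}\langle D\rangle.\tag{4}$$

Apply (4) first to $(Y',D')$. By hypothesis $p_g(Y')=0$ and the cokernel vanishes. By the Hodge index theorem,
$$\nu=\dim\operatorname{rad}\langle D'\rangle\le1.$$
Also the positive index satisfies $b_+(U)\le b_+(Y')=1$.

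Now consider $(Y,D)$. Since $\langle D\rangle$ contains a class of positive square, it is nondegenerate and $b_+(U)=2p_g(Y)$. Hence $p_g(Y)=b_+(U)=0$. The form $\omega$ gives $b+a>0$, while $\nu=b+2a\le1$. Therefore
$$\nu=b=1.$$
In particular, the dual graph of $D$ contains a cycle, and $\langle D'\rangle$ is degenerate.

### Step 2: the de Rham boundary is a Kodaira configuration

The components of $D'$ are orthogonal to a nonzero class of square zero. So their intersection matrix is negative semidefinite, and it is singular. Since $D'$ is connected, the kernel is spanned by a primitive divisor $F=\sum m_jD_j'$ with all $m_j>0$. As $F$ is nonzero in cohomology, the classes $D_j'$ are linearly independent.

Contract $(-1)$-curves in $D'$ as long as possible, no longer requiring normal crossings. The properties just listed persist.

The form $\omega$ shows that $c_1(U')=0$ in integral cohomology. So $K_{Y'}$ is cohomologous to an integral divisor supported on $D'$, and $K_{Y'}\cdot F=0$. If $D'$ is reducible, each component has negative square and is not a $(-1)$-curve, so $K_{Y'}\cdot D_j'\ge0$. In every case it follows that $K_{Y'}\cdot D_j'=0$ for all $j$.

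Thus $F$ is an indecomposable curve of canonical type, and so appears in Kodaira's list [Mu]. Moreover $K_{Y'}$ is cohomologous to $kF$ for an integer $k$, so $K_{Y'}^2=0$. Noether's formula gives $b_2(Y')=10-8q$, where $q$ is the irregularity. Hence $q\le1$.

**If $q=0$**, then $K_{Y'}\sim kF$, and $k<0$ because $p_g=0$. By Castelnuovo's criterion $Y'$ is rational. Since $b_2=10$, it contains a $(-1)$-curve, which forces $k=-1$.

The vanishing cokernel gives $H^1(D')=0$, which excludes the types $I_n$. Independence of the components shows that $F$ has at most nine of them. The remaining types are
$$II,\ III,\ IV,\ I_0^*,\dots,I_4^*,\ IV^*,\ III^*,\ II^*.$$
This is part 2 of the conclusion. In this case $b_1(U)=0$, and the Euler number is $e(U)=12-e(F)$.

**If $q=1$**, then $b_2(Y')=2$, so $F$ is irreducible. If $F$ were rational, it would support a fibre of the Albanese map. The other fibres would give infinitely many compact curves in $U$, which is impossible since $X$ is affine. So $F$ is a smooth elliptic curve, of type $I_0$, and $e(U)=0$.

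The boundary of a regular neighbourhood of $F$ is determined by the weighted dual graph of its snc model. So it is the same as for a fibre of an elliptic surface. The fundamental group of $U$ at infinity is therefore
$$\pi_1^\infty\cong\mathbb Z^2\rtimes_{\mu_F}\mathbb Z,\tag{5}$$
where $\mu_F$ is the Kodaira monodromy. In particular it is solvable.

### Step 3: the Betti boundary is an anticanonical cycle

Let $\Delta\le D$ be the polar divisor of $\omega$. It is nonzero because $p_g(Y)=0$. Each rational component of $\Delta$ meets the rest of $\Delta$ in at least two points, because the residue of $\omega$ on it is a nonzero 1-form with simple poles.

A *twig* is a chain of rational components of $D$ whose first member has valence one in the dual graph and whose other members have valence two. Induction from the tip shows that no component $C$ of a twig lies in $\Delta$. Hence $\Delta\cdot C\le1$ and
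$$(K_Y+\Delta)\cdot C\le-1-C^2.$$
Since $K_Y+\Delta$ is effective, $C^2\ge0$ is impossible. Contracting $(-1)$-curves in twigs preserves the snc condition. So we may assume that all twig components have square at most $-2$.

The 3-manifold at infinity is the plumbing along the dual graph of $D$ [Ne]. Delete the maximal twigs from the graph, and cut the manifold along the tori corresponding to the remaining edges. Each remaining vertex $v$ gives a Seifert fibred piece. Its base orbifold has the genus of $D_v$, one boundary circle for each remaining edge at $v$, and one cone point of order at least two for each attached twig.

Each base has a boundary circle, since the graph is connected and contains a cycle. No base is a disc with at most one cone point, since then $v$ would belong to a twig. So all boundary tori are $\pi_1$-injective. By van Kampen's theorem for graphs of groups, the group of each piece injects into $\pi_1^\infty$.

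Solvability now excludes bases of negative orbifold Euler characteristic, since their groups contain nonabelian free groups. At a vertex on the cycle the base has at least two boundary circles, so it must be an annulus without cone points. Hence $D$ is a cycle of rational curves.

The residue condition gives $\Delta=D$, so $K_Y+D\sim0$. In particular $Y$ has Kodaira dimension $-\infty$. Its Albanese map contracts $D$, which supports a divisor of positive square. So $Y$ is rational.

### Step 4: the cycle is determined by $F$

We use the integral affine description of anticanonical cycles [GHK; Ma]. Let $d_1,\dots,d_n$ be the self-intersection numbers in the cycle, extended periodically. Define vectors by
$$v_0=(1,0),\qquad v_1=(0,1),\qquad v_{i-1}+v_{i+1}=-d_iv_i.$$
Then $v_{i+n}=\mu v_i$, where
$$\mu=M_{d_1}\cdots M_{d_n},\qquad M_d=\begin{pmatrix}0&-1\\1&-d\end{pmatrix}.$$
The plumbed manifold is a torus bundle, and $\pi_1^\infty\cong\mathbb Z^2\rtimes_\mu\mathbb Z$.

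Lift the rays through the $v_i$, in counterclockwise order, to the universal cover of $\mathbb R^2\setminus0$. This determines a lift $\tilde\mu\in\widetilde{\mathrm{SL}}_2(\mathbb Z)$, the braid group on three strands. Its abelianization $\ell$ takes the value $3$ on a quarter turn and $12$ on a full turn. It takes the value $1$ on the lift of $\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right)$ that has fixed points. Since $M_d$ is a quarter turn times the $d$-th power of this matrix, Noether's formula gives
$$\ell(\tilde\mu)=\sum(3+d_i)=12-e(U).\tag{6}$$

Let $[k_1,k_2,k_3]$ denote the cycle consisting of three $(-1)$-curves separated by chains of $k_1,k_2,k_3$ curves of square $-2$. Matrix multiplication gives
$$\ell=6+k_1+k_2+k_3,\qquad \operatorname{tr}\mu=k_1k_2+k_2k_3+k_3k_1-k_1k_2k_3-2.$$
Assign a model cycle, with monodromy $\mu_0$, to each $F$.

| $F$ | Model cycle | $\ell$ | $\mu_0$ |
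|---|---|---|---|
| $II,III,IV$ | $(-3,-1),\ (-2,-1),\ (-1,-1)$ | $2,3,4$ | trace $1,0,-1$ |
| $I_k^*$ | $[k,0,0]$ | $6+k$ | $-M_{-2}^k$ |
| $IV^*,III^*,II^*$ | $[1,1,0],\ [1,1,1],\ [2,1,1]$ | $8,9,10$ | trace $-1,0,1$ |
| $I_0$ | $[2,2,2]$ | $12$ | identity |

Comparison with Kodaira's table shows that $\ell(\tilde\mu_0)=12-e(U)$ and that $\mu_0$ is conjugate to $\mu_F^{\pm1}$.

We claim that $\tilde\mu$ and $\tilde\mu_0$ are conjugate. If $F=I_0$, the group (5) is abelian, so $\mu=1$. Otherwise its first Betti number is one, and $\mathbb Z^2$ is the kernel of its map to $H_1/\text{torsion}$. So $\mu$ is $\mathrm{GL}_2(\mathbb Z)$-conjugate to $\mu_0^{\pm1}$. For the matrices in the table, this implies $\mathrm{SL}_2(\mathbb Z)$-conjugacy to $\mu_0^{\pm1}$.

If the exponent is $-1$, then (6) gives $\ell\equiv-\ell\pmod{12}$. So $\ell$ is $6$ or $12$, and $\mu_0=\pm1$ is its own inverse. Thus $\mu$ is always conjugate to $\mu_0$. The lifts have the same value of $\ell$, so they are conjugate too.

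We may therefore assume $\tilde\mu=\tilde\mu_0$. This transformation fixes no ray, because either $\mu_0$ has no positive eigenvalue or $\tilde\mu_0$ is a full turn. So each of the two cycles gives a periodic unimodular fan covering the whole universal cover.

These fans have a common periodic unimodular refinement. It is obtained from each by repeatedly inserting the sum of two adjacent vectors, and this operation is the blow-up of a node of the cycle. Hence, after blowing up and down in the boundary, **$D$ is the model cycle.**

### Step 5: the equations

For $F=II,III,IV$, contract a $(-1)$-curve of $D$. The boundary becomes an irreducible nodal anticanonical curve of square $1,2,3$ respectively. In all other cases $D$ is nef and $D^2=3$.

So $Y$ is a weak del Pezzo surface. In its anticanonical model, the complement of the boundary is normal and affine, and it receives a proper birational map from $U$. It is therefore $\operatorname{Spec}\mathbb C[U]=X$. This settles the types $E_8,E_7,E_6$.

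For the cycle $[k_1,k_2,k_3]$, the anticanonical model is a cubic surface. Its boundary is a triangle of lines, with singularities $A_{k_1},A_{k_2},A_{k_3}$ at the vertices. Here $A_0$ means a smooth point. After translating coordinates, $X$ has equation
$$xyz+\epsilon_1x^2+\epsilon_2y^2+\epsilon_3z^2+b_1x+b_2y+b_3z+c=0.$$
Homogenize with a variable $w$, set $z=1$, and complete the square in $x,y$. Near the corresponding vertex the equation becomes
$$x'y'=\epsilon_3w+b_3w^2+cw^3+\frac{-b_1b_2w^4+(\epsilon_1b_2^2+\epsilon_2b_1^2)w^5}{1-4\epsilon_1\epsilon_2w^2}.$$
So this vertex has type $A_k$, where $k$ is the position, counted from zero, of the first nonzero term of
$$\epsilon_3,\quad b_3,\quad c,\quad b_1b_2,\quad\epsilon_1b_2^2+\epsilon_2b_1^2.$$
The other two vertices are treated symmetrically. Up to permuting coordinates, we get the following conditions.

- $[0,0,0]$: all $\epsilon_i\ne0$.
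- $[k,0,0]$ with $k\ge1$: $\epsilon_1\epsilon_2\ne0$ and $\epsilon_3=0$. For $k=1$, $b_3\ne0$. For $k=2$, $b_3=0$ and $c\ne0$. For $k=3,4$, $b_3=c=0$, and respectively two or exactly one of $b_1,b_2$ are nonzero.
- $[1,1,0]$: $\epsilon_2=\epsilon_3=0$ and $\epsilon_1b_2b_3\ne0$.
- $[1,1,1]$: all $\epsilon_i=0$ and $b_1b_2b_3\ne0$.
- $[2,1,1]$: all $\epsilon_i=0$, $b_3=0$ and $b_1b_2c\ne0$.
- $[2,2,2]$: all $\epsilon_i=b_i=0$ and $c\ne0$.

The last case is $(\mathbb C^*)^2$. In the other cases, rescaling the coordinates and the equation gives the table of Theorem 1. The invariants $e(U)$ and $\pi_1^\infty$ distinguish the types. This proves part 1.

### Step 6: the Dolbeault surface

Let $V$ be as in part 3. After Stein factorization, adjunction shows that the general fibre has genus one and that $V$ contains no $(-1)$-curve. Complete $V$ to a relatively minimal elliptic surface $\bar V$. Since $V$ has one end, its complement is a single fibre.

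From $b_1(V)=b_+(V)=0$ we get $q(\bar V)=p_g(\bar V)=0$. The divisor of the symplectic form is supported on the missing fibre and is orthogonal to its components. So it is a rational multiple of that fibre, and the multiple is negative because $p_g=0$. By Castelnuovo's criterion $\bar V$ is rational.

The missing fibre has Euler number $12-e(U)=e(F)$, and the group at infinity is (5). These data determine its Kodaira type, which is therefore $F$. This proves Theorem 2, and hence Theorem 1. ∎
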